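\documentclass[11pt,twoside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\SA}{\mathrm{SA}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Universality of the Schur-Agler Algebra of the Tridisk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Agler's theorem identifies the functions on the polydisk which have
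  a unitary transfer function realization with those which are
  contractive on all commuting contractions.  We show that the
  resulting algebra in three variables contains, completely
  isometrically, the corresponding algebra in any number of variables.
  Hence every separable unital commutative operator algebra is a
  quotient of one of its subalgebras.  It also follows that there are
  scalar functions on the tridisk of arbitrarily small supremum norm,
  all of whose powers have Agler norm one.
\end{abstract}

\maketitle

\section{Introduction}

Realization and interpolation theorems modelled on those of Agler
\cite{Ag} now hold in great generality.  Dritschel, Marcantognini and
McCullough \cite{DMM} prove them for any collection $\Psi$ of test
functions on a semigroupoid.  Such theorems concern an algebra
$H^\infty(\mathcal K_\Psi)$ whose norm is built from $\Psi$, and they
leave the problem of saying what this algebra is.

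The basic case is that of the coordinate functions on $\D^d$.  For
$d\le2$ the algebra is $H^\infty(\D^d)$, by the inequalities of von
Neumann and And\^o \cite{An}.  In this paper we prove that for $d=3$ it
already contains the algebras for all $d$.  So any norm behavior
displayed by commuting contractions, however many, is displayed by
fixed functions of three of them.

The norm for $d=3$ differs from the supremum norm by examples of
Kaijser and Varopoulos \cite{Va} and of Crabb and Davie \cite{CD}.
Varopoulos and Dixon \cite{Va,Di} made the discrepancy arbitrarily
large by letting $d$ grow.  Fixed $d$ has seemed much tamer.  Hartz
\cite{Ha} showed that on $\D^3$ the ratio of the two norms is bounded
on homogeneous polynomials, and is $O(\log n)$ on polynomials of
degree $n$.  Whether it is bounded on all polynomials was a
long-standing question (see \cite{Ha,HW}), and a negative answer is
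announced in the recent preprint \cite{VN}.  That statement is an
immediate consequence of our main theorem.  Inequivalence of the norms
does not by itself say anything about spectra, or about which algebras
occur as subalgebras.  For the theory in infinitely many variables,
see Knese \cite{Kn}.

Part of the proof is pure function theory on the bidisk.  Related
pathology of $H^\infty(\D^2)$ appears in the corona counterexample of
Pan, Wang and Yu \cite{PWY}.  Neither \cite{VN} nor \cite{PWY} is used
here.  The ideas we borrow are older: dominating sequences \cite{BSZ},
the operator Schur algorithm, outer factorization \cite{De}, Wick
calculus \cite{Ja}, and the first order comparison behind the
Trotter-Chernoff product formula \cite{Ch}.

The paper is arranged as follows.  The remainder of this section fixes
notation and states the results.  Section~2 constructs bounded
functions on the bidisk which are constant on prescribed graphs of
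M\"obius maps.  Section~3 shows that such graphs can be so arranged
that every bounded function is, somewhere, almost a function of a
given one.  In Section~4 this lets two variables imitate an arbitrary
product of matrix balls, and lets three variables imitate two such
products.  Section~5 shows that two such products can imitate any
number of commuting contractions.  The main theorems are proved in
Sections~6 and~7, and Section~8 gives examples.

\subsection{The Agler norm}

For a holomorphic $f:\D^d\to M_q$ let
\[
  \|f\|_\SA=\sup\|f(T_1,\dots,T_d)\|\in[0,\infty],
\]
the supremum being over commuting strict contractions.  The scalar
functions of finite norm form the \emph{Schur-Agler algebra} $\SA_d$.
This is $H^\infty(\mathcal K_\Psi)$ for $\Psi=\{z_1,\dots,z_d\}$.  The
norm is lower semicontinuous for locally uniform convergence, and is
unchanged by a disk automorphism in any variable.

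An \emph{Agler map} is a holomorphic $\varphi:\D^3\to\D^d$ whose
coordinates have Agler norm at most one.  For such a map
$\|f\circ\varphi\|_\SA\le\|f\|_\SA$.

\subsection{Transfer functions}

Given operators $b=(b_{kl})_{k,l=0,1}:\C^q\oplus\cE'\to\C^q\oplus\cE$
and $a:\cE\to\cE'$ with $\|b\|\,\|a\|<1$, put
\[
  W(b,a)=b_{00}+b_{01}a(1-b_{11}a)^{-1}b_{10}.
\]
Thus $W(b,a)=b_{00}+b_{01}e$, where the \emph{state} $e$ is the unique
solution of $e=a(b_{10}+b_{11}e)$.  If $\|b\|\le1$ and $\|a\|<1$, then
$\|W(b,a)\|\le1$ and $\|e\|\le\|a\|/(1-\|a\|)$.  Agler's theorem says
that $\|f\|_\SA\le1$ exactly when
$f(z)=W(U,\bigoplus_j z_j1_{\mathcal H_j})$ for a unitary $U$.

A \emph{ball} is the open unit ball of a finite $\ell^\infty$-sum of
spaces of rectangular matrices.  Its automorphism group is transitive,
and it is invariant under entrywise conjugation.  A \emph{Schur
function} is a holomorphic function whose values are contractions.  If
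$X$ and $Y$ are balls, a function $f:X\times Y\to M_q$ \emph{splits}
if
\[
  f(x,y)=W(b(y),a(x))
\]
for Schur functions $a$ on $X$ and $b$ on $Y$ with $a(0)=0$.

\subsection{The main results}

\begin{theorem}[\textbf{Universality}]\label{thm:main}
  There are holomorphic functions
  $\varphi_1,\varphi_2,\ldots:\D^3\to\D$ with $\|\varphi_j\|_\SA\le1$
  such that, for all $d$ and $q$ and every holomorphic
  $f:\D^d\to M_q$, the following are equivalent:
  \begin{itemize}
  \item[(i)] $f$ has a unitary transfer function realization on $\D^d$;
  \item[(ii)] $f(\varphi_1,\dots,\varphi_d)$ has a unitary transfer
    function realization on $\D^3$.
  \end{itemize}
  Thus $\|f(\varphi_1,\dots,\varphi_d)\|_\SA=\|f\|_\SA$, and
  composition is a unital completely isometric homomorphism of $\SA_d$
  into $\SA_3$.
\end{theorem}

By And\^o's theorem, three cannot be replaced by two.  The second
result is an analogue of the Wiener-Pitt phenomenon for measure
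algebras \cite{WP}.

\begin{theorem}[\textbf{Hidden spectrum}]\label{thm:spec}
  For every $\epsilon\in(0,1)$ there is an $f\in\SA_3$ such that
  \[
    \|f\|_\infty\le\epsilon,\qquad \|f^k\|_\SA=1\quad(k\ge1),\qquad
    (1-f)^{-1}\notin\SA_3 .
  \]
  In particular, $\SA_3$ is not inverse closed in $H^\infty(\D^3)$,
  and $\D^3$ is not dense in its maximal ideal space.
\end{theorem}

\section{Configurations of graphs}

In this section and the next, $Y$ is a ball.  We identify $\D$ with
the upper half-plane $\HH$ whenever this is convenient.

\subsection{Graphs and separating functions}

A \emph{graph} is a set $\Gamma_m=\{(w,mw):w\in\HH\}$ with
$m\in SL_2(\R)$.  Write $\Gamma$ for the diagonal.  The group
$\cG=SL_2(\R)\times SL_2(\R)$ acts coordinatewise on $\HH^2$.  It
permutes the graphs transitively and preserves the quantity
\[
  [\Gamma_m,\Gamma_{m'}]=|\tr(m^{-1}m')|.
\]
If this is less than $2$, then $m^{-1}m'$ is elliptic and the graphs
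meet.

Let $\cA$ be the algebra of bounded holomorphic functions on $\HH^2$
which extend continuously to $(\overline\HH\setminus B)^2$ for some
finite $B\subset\R$.  It is $\cG$-invariant.  Let $I_\eta$ be the open
$\eta$-neighborhood of $[0,1]$ in $\C$.  Constants implied by
$O(\eta)$ are absolute.

\begin{lemma}\label{lem:sep}
  Given $\eta>0$ and $n$, there is an $M$ with the following property.
  If $\mathcal P,\mathcal Q$ are sets of at most $n$ graphs and
  $[L,L']\ge M$ for all $L\in\mathcal P$, $L'\in\mathcal Q$, then some
  $I_\eta$-valued $\lambda\in\cA$ equals $1$ on the graphs in
  $\mathcal P$ and $0$ on those in $\mathcal Q$.
\end{lemma}

\begin{proof}
  For small $\eta'$, let $\Theta:\D\to I_{\eta'}$ be conformal, with
  $\Theta(0)=0$ and $\Theta(r)=1$, where $0<r<1$.  If
  $[L,L']=\mu+1/\mu$ with $\mu>1$, move $L'$ to $\Gamma$ and $L$ to
  $\{w_2=\mu^2w_1\}$.  The function $v=\sqrt{w_2}/\sqrt{w_1}$ has
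  positive real part.  So $t=(v-1)/(v+1)$ is a $\D$-valued member of
  $\cA$, equal to $0$ on $L'$ and to $t_0=(\mu-1)/(\mu+1)$ on $L$.
  For large $M$ we have $t_0>r$.  Put
  $\lambda_{LL'}=\Theta(rt/t_0)$ and
  $\lambda=1-\prod_L(1-\prod_{L'}\lambda_{LL'})$.
\end{proof}

\begin{definition}
  A \emph{configuration} is a finite set of graphs, each carrying a
  \emph{label} in $Y$, which has a \emph{witness}.  This is a map
  $\psi:\HH^2\to Y$ with entries in $\cA$ and $\|\psi\|_\infty<1$
  which on each graph is constantly equal to the label.
\end{definition}

If $\cD$ is a configuration and $g\in\cG$, then $g\cD$, with the labels
carried along, is a configuration.  We may also apply an automorphism
of $Y$ to the labels, and so assume that any one given label is $0$.

Let $R_\alpha\in SL_2(\R)$ be rotation by $\alpha$, and put
$m_N(\alpha,\beta)=R_\beta\operatorname{diag}(N,1/N)R_\alpha$.  For
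$l\in SL_2(\R)$,
\begin{equation}\label{eq:trace}
  \tr(l^{-1}m_N(\alpha,\beta))=NF_l(\alpha,\beta)+O(1/N),\qquad
  F_l(\alpha,\beta)=(R_\alpha l^{-1}R_\beta)_{11}.
\end{equation}
Here $F_l(\alpha,\beta)=0$ exactly when $l$ maps the line through
$R_\alpha^{-1}\binom01$ to the line through $R_\beta\binom10$.

\begin{lemma}\label{lem:union}
  If $\cC$ and $\cD$ are configurations, then so is $\cC\cup g\cD$ for
  some $g\in\cG$ which fixes the first coordinate.
\end{lemma}

\begin{proof}
  Take $g=(1,m_N(\alpha,\beta))$ with $\alpha,\beta$ generic.  By
  \eqref{eq:trace}, $[L,gL']\to\infty$ as $N\to\infty$ for all
  $L\in\cC$, $L'\in\cD$.  If $\psi,\phi$ are witnesses, then
  $\lambda\psi+(1-\lambda)\phi\circ g^{-1}$ is a witness for the
  union, where $\lambda$ comes from Lemma~\ref{lem:sep} with $\eta$
  small.
\end{proof}

\begin{lemma}\label{lem:wire}
  By adding graphs labelled $0$, any configuration can be enlarged to
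  one in which the union of the graphs labelled $0$ is connected.
\end{lemma}

\begin{proof}
  Distinct M\"obius maps agree at no more than two points.  So for
  each $\Gamma_m$ labelled $0$ there are $\alpha_m,\beta_m$ with
  $F_m(\alpha_m,\beta_m)=0$ and $F_l(\alpha_m,\beta_m)\ne0$ for every
  $\Gamma_l$ with nonzero label.  Choose $\beta$ with
  $F_l(\alpha_m,\beta)\ne0$ for all these $l$ and $m$.  Add the graphs
  of $m_N(\alpha_m,\beta_m)$ and $m_N(\alpha_m,\beta)$, with $N$ large.

  The first of these meets $\Gamma_m$, by \eqref{eq:trace}.  Since
  rotations fix $i$, two graphs of the form $m_N(\cdot,\cdot)$ which
  share one of their two angles also meet.  This gives connectedness.
  Finally $[\Gamma_l,L]\to\infty$ for every new graph $L$.  Multiply
  the old witness by a function from Lemma~\ref{lem:sep} which is $1$
  on the $\Gamma_l$ and $0$ on the new graphs.
\end{proof}

\subsection{Adding a layer of copies}

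We need to add many copies of a configuration at once, at a density
which does not deteriorate when this is repeated.  For $x\in\R$ write
$w-x=(w_1-x,w_2-x)$, and let $|w|=\max(|w_1|,|w_2|)$.

\begin{lemma}\label{lem:local}
  Let $\mathcal P$ be a finite set of graphs $\Gamma_m$ with
  $m\infty\ne\infty$.  There is an $\ell_0\ge1$ such that for each
  $\eta>0$ there are a constant $C_\eta$ and an $I_\eta$-valued
  $\kappa\in\cA$, equal to $1$ on these graphs, with the following
  property.  If $\ell\ge\ell_0$, $J\subset\mathbb Z$ is finite and
  $w\in\HH^2$, then
  \begin{equation}\label{eq:tail}
    \sideset{}{'}\sum_{j\in J}|\kappa(w-j\ell)|
    \le C_\eta\max\bigl(\ell,\ \min_{j\in J}|w-j\ell|\bigr)^{-2},
  \end{equation}
  where the sum omits at most two indices, depending on $w$.
\end{lemma}

\begin{proof}
  Write $m=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$
  with $c>0$.  Then $v=-i\sqrt{cw_1+d}\,\sqrt{cw_2-a}$ has positive
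  real part and equals $1$ on $\Gamma_m$.  With $\Theta$ and $r$ as in
  Lemma~\ref{lem:sep}, put
  \[
    k_m=\Bigl(1-\Theta\Bigl(r\,\frac{v-1}{v+1}\Bigr)\Bigr)^4,\qquad
    \kappa=1-\prod_m(1-k_m).
  \]
  For small $\eta'$ this is $I_\eta$-valued, and it is $1$ on each
  $\Gamma_m$.  Since $k_m=O(|v|^{-4})$, we have
  $|\kappa(w)|\le C|w_1w_2|^{-2}$ once $|w_1|,|w_2|\ge\ell_0/2$, where
  $\ell_0$ depends only on $\mathcal P$.

  Omit the integers $j_1,j_2$ nearest to $\re w_1/\ell$ and
  $\re w_2/\ell$.  For other $j$ we have
  $|w_k-j\ell|\ge\ell|j-j_k|/2$, so
  \[
    |\kappa(w-j\ell)|\le
    4C|w-j\ell|^{-2}\bigl(|j-j_1|^{-2}+|j-j_2|^{-2}\bigr).
  \]
  Summing gives \eqref{eq:tail}.
\end{proof}

\begin{lemma}\label{lem:layer}
  Let $\cD$ be a configuration which contains $\Gamma$ with label $0$,
  and whose other graphs $\Gamma_m$ satisfy $m\infty\ne\infty$.  There
  is an $\ell>0$, depending only on $\cD$, with the following
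  property.  For any configuration $\cC$ containing $\Gamma$ with
  label $0$ there is a finite $B\subset\R$ such that, for each compact
  $I\subset\R\setminus B$ and all sufficiently small $s>0$,
  \[
    \cC\cup\bigcup_{j\in J}g_j\cD,\qquad\text{where }
    g_j(w)=s(w+j\ell),\quad J=\{j\in\mathbb Z:sj\ell\in I\},
  \]
  is a configuration.
\end{lemma}

\begin{proof}
  Let $\psi,\phi$ be witnesses for $\cC,\cD$, and let $\cC',\cD'$ be
  these configurations with $\Gamma$ removed.

  We first separate the copies from each other.  If $m,m'$ have lower
  left entries $c,c'\neq0$, then
  $[\Gamma_m,\Gamma_{m'}+x]=|cc'|x^2+O(|x|)$ for large real $x$.  Fix
  $\eta_0>0$, take $\kappa$ from Lemma~\ref{lem:local} for $\cD'$ and
  $\eta_0$, and put $\kappa_j=\kappa\circ g_j^{-1}$.  Take $\ell$ so
  large that $C_{\eta_0}\ell^{-2}\le\eta_0$ and that
  Lemma~\ref{lem:sep} supplies, for $j\ne k$, $I_{\eta_0}$-valued
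  functions $\lambda_{jk}=1-\lambda_{kj}$ equal to $1$ on $g_j\cD'$
  and $0$ on $g_k\cD'$.  Then
  \[
    \chi_j=\kappa_j\prod_{k\ne j}(1-\kappa_k\lambda_{kj})
  \]
  is $1$ on $g_j\cD'$ and $0$ on the other $g_k\cD'$.  At any point,
  all but two of the $|\kappa_j|$ sum to at most $\eta_0$.  For
  $u,v,t\in[0,1]$,
  \[
    u(1-v(1-t))+v(1-ut)=u+v-uv\le1 .
  \]
  Hence $\sum_j|\chi_j|\le1+O(\eta_0)$.  Choose $\eta_0$, and with it
  $\ell$, so that
  \[
    \|\phi\|_\infty\sum_j|\chi_j|\le\rho<1,
  \]
  with $\rho$ independent of $s$ and $J$.  This choice involves only
  $\cD$.

  Next we separate the copies from $\cC'$.  Let $\Gamma_m\in\cC'$ have
  entries $a,b,c,d$, let $\Gamma_{m'}\in\cD'$, and put $x=sj\ell$.
  Uniformly for bounded $x$,
  \[
    [\Gamma_m,g_j\Gamma_{m'}]=s^{-1}|c'|\,|cx^2+(d-a)x-b|+O(1)
    \qquad(s\to0).
  \]
  The polynomial here is nonzero, as $m\ne\pm1$.  Let $B$ contain the
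  real zeros of these polynomials, and be such that $\psi$ is
  continuous on $(\overline\HH\setminus B)^2$.

  Fix $\eta>0$.  For small $s$, Lemma~\ref{lem:sep} gives
  $I_\eta$-valued $\lambda_j$ equal to $1$ on $g_j\cD'$ and $0$ on
  $\cC'$.  Take $\tilde\kappa$ from Lemma~\ref{lem:local} for $\cD'$
  and $\eta$, and put
  \[
    \mu_j=\lambda_j\cdot\tilde\kappa\circ g_j^{-1},\qquad
    \psi'=\psi\prod_j(1-\mu_j)+\sum_j\mu_j\chi_j\,\phi\circ g_j^{-1}.
  \]
  This vanishes on $\Gamma$, equals $\psi$ on $\cC'$, and equals
  $\phi\circ g_j^{-1}$ on $g_j\cD'$.  It remains to bound its norm.

  Choose $\Lambda$ with $C_\eta\Lambda^{-2}\le\eta$.  Suppose first
  that $|w-sj\ell|\ge s\Lambda$ for all $j\in J$, and let
  $t=\min(1,\max_j|\mu_j(w)|)$.  By \eqref{eq:tail}, all but two of
  the $|\mu_j(w)|$ sum to $O(\eta)$, and each $\mu_j(w)$ is within
  $O(\eta)$ of $[0,1]$.  Therefore
  \[
    \|\psi'(w)\|\le(1-t)\|\psi\|_\infty+t\rho+O(\eta).
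  \]
  Otherwise $w$ is within $s\Lambda$ of $\{(x,x):x\in I\}$, where
  $\psi$ is continuous and zero.  By \eqref{eq:tail} the product
  $\prod(1-\mu_j)$ is bounded independently of $s$.  So here
  $\|\psi'(w)\|\le o(1)+\rho+O(\eta)$, uniformly as $s\to0$.  Taking
  $\eta$ and then $s$ small gives $\|\psi'\|_\infty<1$.
\end{proof}

\subsection{Dominating families of copies}

Let $\mathcal S$ denote the class of holomorphic maps of $\HH^2$ into
the closed unit ball of some Hilbert space.

\begin{proposition}\label{prop:plant}
  Let $\cC,\cD$ be configurations, and let $L\in\cC$ and $L'\in\cD$
  have label $0$.  Let $o\in L'$, let $K\subset L$ be compact, and let
  $\delta>0$.  There is a finite $G\subset\cG$ such that
  $\cC\cup\bigcup_{g\in G}g\cD$ is a configuration and
  \[
    \sup_K\|h\|\le\max_{g\in G}\|h(go)\|+\delta
    \qquad(h\in\mathcal S).
  \]
\end{proposition}

\begin{proof}
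  Moving $\cC$ and $\cD$ separately, assume $L=L'=\Gamma$ and
  $o=(i,i)$.  After a rotation about $o$, $\cD$ satisfies the
  hypothesis of Lemma~\ref{lem:layer}.  Apply that lemma repeatedly,
  each time to the configuration just obtained.  The number $\ell$
  stays the same.

  At step $k$, let $I$ be $[-k,k]$ with short intervals about the
  current exceptional set removed.  We can take these intervals and
  $s_k<1/k$ so small that all of $[-k,k]$, outside a set of measure
  $2^{-k}$, is within $s_k\ell$ of $I\cap s_k\ell\mathbb Z$.  Identify
  $\Gamma$ with $\HH$.  The points $g_jo=s_kj\ell+is_k$, taken over
  all steps, then accumulate nontangentially at almost every real
  number.  By Fatou's theorem, the supremum over these points of the
  modulus of a bounded holomorphic function is its norm.

  If no finite number of steps sufficed, there would be a
  counterexample $h_k$ for the first $k$ steps, for every $k$.
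  Pairing with unit vectors makes the $h_k$ scalar.  A normal limit
  contradicts the previous paragraph.
\end{proof}

\section{A Ramsey property of the bidisk}

Let $P$ be a finite set of points lying on the graphs of a
configuration.  Each point has a well defined label.  A function $h$ is
\emph{$\epsilon$-determined on $P$} if $\|h(p)-h(p')\|\le\epsilon$
whenever $p,p'\in P$ have the same label.

\begin{theorem}\label{thm:ramsey}
  Let $\cD$ be a configuration, $P$ a finite set of points on its
  graphs, and $\epsilon>0$.  There are a finite $G\subset\cG$ and a
  configuration containing $g\cD$ for all $g\in G$ such that, for
  every $h\in\mathcal S$, some $h\circ g$ with $g\in G$ is
  $\epsilon$-determined on $P$.
\end{theorem}

\begin{proof}
  First suppose all points of $P$ have the same label, which we take
  to be $0$.  By Lemma~\ref{lem:wire} we may assume that the graphs of
  $\cD$ labelled $0$ have connected union.  Enlarge $P$ to contain
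  their points of intersection, and fix $o\in P$.  In each such graph
  $L$ choose a compact disk $K_L$ with $P\cap L$ in its interior.  Let
  $K=\bigcup K_L$.

  We claim that if $\delta$ is small, then any $h\in\mathcal S$ with
  \begin{equation}\label{eq:flat}
    \sup_K\|h\|\le\|h(o)\|+2\delta
  \end{equation}
  is $\epsilon$-determined on $P$.  Put $a=\|h(o)\|$ and
  $u=a(a+2\delta)-\re\langle h,h(o)\rangle$.  This function is harmonic
  and nonnegative on each $K_L$, and $u(o)\le2\delta$.  Harnack's
  inequality, applied along chains of intersecting graphs, gives
  $u\le C\delta$ on $P$, with $C$ independent of $h$ and $\delta$.  As
  $\|h(p)-h(o)\|^2\le4\delta^2+2u(p)$, the claim follows.

  Now build a finite tree of copies of $\cD$, with $\cD$ at the root.
  Given a copy $g\cD$, apply Proposition~\ref{prop:plant} to the
  configuration built so far, once for each of the sets
  $gK_L\subset gL$.  The copies added are the children of $g\cD$.
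  Continue for more than $1/\delta$ generations.

  If $h\circ g$ fails \eqref{eq:flat}, then $g\cD$ has a child
  $g'\cD$ with $\|h(g'o)\|>\|h(go)\|+\delta$.  Since $\|h\|\le1$, this
  cannot persist through all generations.  So some $h\circ g$
  satisfies \eqref{eq:flat}.

  In general let $y_1,\dots,y_r$ be the labels of points of $P$.  Put
  $\cC_0=\cD$ and $P_0=P$.  Apply the case just proved to $\cC_{k-1}$
  and the points of $P_{k-1}$ labelled $y_k$.  This gives $\cC_k$ and
  $G_k$, and we put $P_k=G_kP_{k-1}$.  Given $h$, choose
  $g_r\in G_r$ for $h$, then $g_{r-1}\in G_{r-1}$ for $h\circ g_r$,
  and so on.  Since $g_{k-1}\cdots g_1P\subset P_{k-1}$, the function
  $h\circ g_r\cdots g_1$ is $\epsilon$-determined on $P$.  Thus
  $\cC_r$ and $G=G_r\cdots G_1$ are as required.
\end{proof}

\section{Realization over a product of two balls}

\subsection{Real labels}

Let $Y_\R$ be the set of points of $Y$ with real entries.  For
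$y\in Y$ put
\[
  \gamma_y(\zeta)=\re y+\zeta\im y,\qquad
  N_y=\{\zeta\in\C:|\zeta|<2,\ \|\gamma_y(\zeta)\|<\tfrac12(1+\|y\|)\},
\]
with real and imaginary parts taken entrywise.  The domain $N_y$ is
convex and symmetric about $\R$, and it contains $[-i,i]$.

\begin{lemma}\label{lem:hol}
  Let $H_y$, $y\in Y$, be uniformly bounded holomorphic maps of $N_y$
  into a Hilbert space.  Suppose there is a function $h$ on $Y_\R$
  with $H_y(t)=h(\gamma_y(t))$ for all $y$ and all real $t\in N_y$.
  Then $y\mapsto H_y(i)$ is holomorphic on $Y$.
\end{lemma}

\begin{proof}
  We may assume the values are scalar.  If $u\in Y_\R$ and $v$ is real
  with $\|v\|=(1-\|u\|)/4$, then $\D\subset N_{u+iv}$.  So $h$ is
  continuous, by the Schwarz lemma.

  Each point of $Y$ has a neighborhood $O$ such that the $N_y$,
  $y\in O$, contain a common convex domain $N\supset[-i,i]$.  By
  Vitali's theorem $H_y(\zeta)$ is jointly continuous on $O\times N$.
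  Write $y=u+iv$.  For $\beta\in C_c^\infty(O)$ the function
  \[
    \zeta\mapsto\int H_{u+iv}(\zeta)\,
    (\partial_{v_k}\beta-\zeta\,\partial_{u_k}\beta)\,du\,dv
  \]
  is holomorphic on $N$.  It vanishes for real $\zeta$, because then
  $H_{u+iv}(\zeta)=h(u+\zeta v)$.  So it vanishes at $\zeta=i$.  These
  are the Cauchy-Riemann equations in the sense of distributions.
\end{proof}

\begin{lemma}\label{lem:seed}
  Let $\Pi$ be a finite set of pairs $(y,t)$ with $y\in Y$ and
  $t\in N_y\cap\R$.  There are a configuration and holomorphic maps
  $\iota_y:N_y\to\HH^2$, one for each $y$ occurring in $\Pi$, such
  that $\iota_y(t)$ lies on a graph labelled $\gamma_y(t)$ for
  $(y,t)\in\Pi$, and all the points $\iota_y(i)$ have the same first
  coordinate.
\end{lemma}

\begin{proof}
  Fix $y$.  Let $k$ map the right half-plane conformally onto $N_y$,
  taking the positive axis onto $N_y\cap\R$.  Define
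  $\iota_y(k(v))=(i/v,iv)$.  For $v>0$ this point lies on the graph
  $\{w_2=v^2w_1\}$, which we label $\gamma_y(k(v))$.  The map
  $\gamma_y(k(\sqrt{w_2}/\sqrt{w_1}))$ is a witness for any finite set
  of these graphs.  Apply an element of $\cG$ so that $\iota_y(i)$ has
  first coordinate $i$.  Then combine the configurations for the
  various $y$ by Lemma~\ref{lem:union}.
\end{proof}

\subsection{A bounded state}

Theorem~\ref{thm:ramsey} applies only to bounded functions, and the
states in a realization are usually unbounded.  One step of the Schur
algorithm isolates a bounded part.  Let $X$ be a ball, and put
$c_x=\|x\|/(1-\|x\|)$.

\begin{lemma}\label{lem:state}
  Let $A(x,w)$ be holomorphic on $X\times r^{-1}\D$, with values
  operators of norm at most $r<1$ on a separable space
  $\cU=\C^q\oplus\mathcal H$.  Put $A_0(w)=A(0,w)$.  For $x\in X$ and
  $w,z\in\D$ there are contractions $a(x,w)$, $\Delta(w)$,
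  $\Delta_*(w)$ on $\cU$ and $b(w,z)$ on $\C^q\oplus\cU$ such that:
  \begin{itemize}
  \item[(a)] $a(\cdot,w)$ is a Schur function vanishing at $0$, and
    $\|a(x,w)\xi\|\le2c_x\|\Delta(w)\xi\|$ for $\xi\in\cU$;
  \item[(b)] $W(A(x,w),z)=W(b(w,z),a(x,w))$, and the state on the
    right is $\Delta_*(w)\hat e(x,w,z)$, where $\hat e$ is holomorphic
    in $(w,z)$ and $\|\hat e\|\le c_x$;
  \item[(c)] $\hat b=(1\oplus\Delta)\bigl(b+(0\oplus A_0^*)\bigr)
    (1\oplus\Delta_*)$ is holomorphic in $(w,z)$, and $\|\hat b\|\le2$.
  \end{itemize}
\end{lemma}

\begin{proof}
  For $|w|\le1$ let $S=(1-A_0^*A_0)^{1/2}$ and
  $S_*=(1-A_0A_0^*)^{1/2}$.  Define $a$ by
  \begin{equation}\label{eq:schur}
    A=A_0+S_*a(1+A_0^*a)^{-1}S .
  \end{equation}
  The right side is an automorphism of the open unit ball of $B(\cU)$
  applied to $a$ (see \cite{Hr}).  So $a(\cdot,w)$ is a Schur function
  vanishing at $0$, and $\|a(x,w)\|\le\|x\|$.

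  Let $J:\C^q\to\cU$ be the inclusion and $Z=0\oplus z1_{\mathcal H}$.
  For $\xi\in\C^q$ and $e\in\cU$, solve
  \begin{equation}\label{eq:loop}
    u=J\xi+Zv,\qquad v=A_0u+S_*e,
  \end{equation}
  and define $b(\xi,e)=(J^*v,\,Su-A_0^*e)$.  The operator
  $\left(\begin{smallmatrix}A_0&S_*\\S&-A_0^*\end{smallmatrix}\right)$
  is unitary, so
  \[
    \|v\|^2+\|Su-A_0^*e\|^2=\|\xi\|^2+\|Zv\|^2+\|e\|^2 .
  \]
  As $\|J^*v\|^2+\|Zv\|^2\le\|v\|^2$, the operator $b$ is a
  contraction.

  Now take $u=(1-ZA)^{-1}J\xi$, $v=Au$ and $e=S_*^{-1}(A-A_0)u$.  These
  satisfy \eqref{eq:loop}, and $J^*v=W(A,z)\xi$.  By \eqref{eq:schur},
  $e=a(Su-A_0^*e)$.  Hence $W(A,z)=W(b,a)$, and $\xi\mapsto e$ is the
  state.  Its norm is at most $c_x$.

  A bounded, uniformly positive operator function on the circle has an
  outer factorization with bounded inverse \cite{De}.  So there are
  bounded holomorphic $D(w)$ and $D_*(w)$, with bounded holomorphic
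  inverses, such that $D^*D=S^2$ and $D_*D_*^*=S_*^2$ almost everywhere
  on the circle.  Put $\Delta=DS^{-1}$ and $\Delta_*=S_*^{-1}D_*$.
  These are unitary almost everywhere on the circle.  They are
  contractions in $\D$, since the column $\binom{A_0}{D}$ and the row
  $(A_0\ D_*)$ are Schur functions.  The three functions
  \begin{align*}
    \hat e&=D_*^{-1}(A-A_0)(1-ZA)^{-1}J,\\
    \hat a&=D_*^{-1}(A-A_0)D^{-1}
           =\Delta_*^{-1}a(1+A_0^*a)^{-1}\Delta^{-1},\\
    \hat b&=\begin{pmatrix}
      J^*A_0(1-ZA_0)^{-1}J&J^*(1-A_0Z)^{-1}D_*\\
      D(1-ZA_0)^{-1}J&D(1-ZA_0)^{-1}ZD_*\end{pmatrix}
  \end{align*}
  are bounded and holomorphic in $(w,z)$.  The state is
  $\Delta_*\hat e$, and solving \eqref{eq:loop} shows that $\hat b$ is
  the operator in (c).  For almost every $|w|=1$ their norms are at
  most $c_x$, $c_x$ and $2$, so the same bounds hold for $w\in\D$.
  Finally $a=(1+aA_0^*)\Delta_*\hat a\Delta$, which gives the
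  inequality in (a).
\end{proof}

\subsection{Replacing two variables by a ball}

\begin{proposition}\label{prop:transfer}
  Let $X,Y$ be balls and let $f:X\times Y\to M_q$ be holomorphic.
  Suppose that for every holomorphic $\psi:\D^2\to Y$ there is a Schur
  function $A$ on $X\times\D$ with
  \begin{equation}\label{eq:hyp}
    f(x,\psi(w,z))=W(A(x,w),z).
  \end{equation}
  Then $f$ splits.
\end{proposition}

\begin{proof}
  Consider triples $\nu=(F,\Pi,\epsilon)$, where $F\subset X$ is
  finite, $\Pi$ is as in Lemma~\ref{lem:seed}, and $\epsilon>0$.  They
  are directed by enlarging $F$ and $\Pi$ and decreasing $\epsilon$.

  \emph{The construction for one $\nu$.}  Take the configuration and
  maps $\iota_y$ from Lemma~\ref{lem:seed}, and let
  $P=\{\iota_y(t):(y,t)\in\Pi\}$.  Apply Theorem~\ref{thm:ramsey} to
  $P$, obtaining $G_1$.  Apply it again, to the resulting
  configuration and the set $G_1P$, obtaining $G_2$ and a
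  configuration with witness $\psi$.  The two functions to which these
  applications will be put are bounded, in Hilbert-Schmidt norm, by a
  number $M$ depending only on $\nu$ and $q$.  We use the tolerance
  $\epsilon/M$ both times.

  Take $A$ as in \eqref{eq:hyp}.  Restricting to the smallest reducing
  subspace containing $\C^q$, we may assume it acts on a separable
  space.  Replace it by $rA(x,rw)$, with $r$ so near $1$ that
  \eqref{eq:hyp} holds to within $\epsilon$ for $x\in F$ and at the
  finitely many points $(w,z)\in G_2G_1\iota_y(i)$.  Apply
  Lemma~\ref{lem:state}.

  Choose $g_2\in G_2$ so that $(\hat e(x,g_2\,\cdot))_{x\in F}$ is
  $\epsilon$-determined on $G_1P$.  Fix any $g_0\in G_1$ and put
  \[
    \hat e_0(x,y)=\hat e(x,g_2g_0\iota_y(i)).
  \]
  Then choose $g_1\in G_1$ so that the finite family of functions
  \begin{equation}\label{eq:second}
    \hat b(g_2g_1\,\cdot)\binom10,\qquad
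    \hat b(g_2g_1\,\cdot)\binom0{\hat e_0(x,y')}
    \quad(x\in F,\ y'\text{ occurring in }\Pi)
  \end{equation}
  is $\epsilon$-determined on $P$.  Put $\sigma_y=g_2g_1\iota_y$.  Then
  $\sigma_y(i)=(w_\nu,z_{\nu,y})$, where $w_\nu$ does not depend on $y$.

  \emph{The limit.}  Take limits along an ultrafilter containing the
  tails of the directed set, working in the ultraproduct of the spaces
  $\cU$.  By Cauchy's estimates, the limit of uniformly bounded
  holomorphic functions is holomorphic.  Let $a(x)$, $A_0$, $\Delta$,
  $\Delta_*$ be the limits of the corresponding operators at $w_\nu$,
  and let $b(y)$ be the limit of $b(\sigma_y(i))$.  Then $a$ is a
  Schur function with $a(0)=0$ which vanishes on $\ker\Delta$, and
  each $b(y)$ is a contraction.

  The limit of $\psi\circ\sigma_y$ agrees with $\gamma_y$ on
  $N_y\cap\R$, and hence on $N_y$.  In particular
  $\psi(\sigma_y(i))\to y$, so
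  \[
    f(x,y)=W(b(y),a(x)).
  \]
  Similarly $\hat e(x,\sigma_y(\zeta))-\hat e(x,g_2g_0\iota_y(\zeta))$
  tends to zero for real $\zeta$, by the choice of $g_2$, and hence
  for $\zeta=i$.  So the state in the last formula is
  $e(x,y)=\Delta_*\hat e_0(x,y)$.

  Let $\cE'$ be the closed span of the ranges of all the $e(x,y)$, and
  let $\cE=(\ker\Delta)^\perp$.  Compose one of the functions
  \eqref{eq:second} with $\iota_y$ and pass to the limit.  By the
  choice of $g_1$, the resulting maps $H_y$ satisfy the hypothesis of
  Lemma~\ref{lem:hol}.  Since $A_0$ does not depend on $y$, part (c)
  of Lemma~\ref{lem:state} now shows that
  \[
    y\mapsto(1\oplus\Delta)\,b(y)\,\xi
  \]
  is holomorphic for $\xi$ in a total subset of $\C^q\oplus\cE'$.  The
  range of $\Delta^*$ is dense in $\cE$, and $b$ is bounded.  So the
  compression $b'(y):\C^q\oplus\cE'\to\C^q\oplus\cE$ of $b(y)$ is a
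  Schur function.

  Let $a'(x):\cE\to\cE'$ be the compression of $a(x)$.  As $a(x)$
  vanishes on $\cE^\perp$ and $e(x,y)$ has range in $\cE'$, the
  equations $e=a(b_{10}+b_{11}e)$ and $f=b_{00}+b_{01}e$ remain true
  for $a',b'$.  Thus $f=W(b',a')$.
\end{proof}

Using the proposition twice lets two balls share a variable.

\begin{theorem}\label{thm:split}
  Let $X,Y$ be balls and let $f:X\times Y\to M_q$ be holomorphic.
  Suppose that
  \begin{equation}\label{eq:three}
    f\bigl(\phi(z_1,z_2),\ \psi(\omega(z_1,z_2),z_3)\bigr)
  \end{equation}
  has Agler norm at most one for all holomorphic $\phi:\D^2\to X$,
  $\omega:\D^2\to\D$ and $\psi:\D^2\to Y$.  Then $f$ splits.
\end{theorem}

\begin{proof}
  Fix $\psi$, and put $\tilde f(z,(x,w))=f(x,\psi(w,z))$ on the product
  of the balls $\D$ and $X\times\D$.  For any $(\phi,\omega)$, the
  function \eqref{eq:three} has a unitary realization.  Solving for
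  the states attached to $z_1$ and $z_3$ puts it in the form
  $W(A(z_3,z_1),z_2)$, with $A$ a Schur function.  By
  Proposition~\ref{prop:transfer},
  \[
    f(x,\psi(w,z))=W(b(x,w),a(z)),\qquad a(0)=0 .
  \]
  The one variable Schur function $a$ has a unitary realization
  $a(z)=zU_{01}(1-zU_{11})^{-1}U_{10}$, in which $U_{00}=0$.
  Substituting gives $f(x,\psi(w,z))=W(A'(x,w),z)$, where
  \[
    A'=\begin{pmatrix}b_{00}&b_{01}U_{01}\\
      U_{10}b_{10}&U_{11}+U_{10}b_{11}U_{01}\end{pmatrix}.
  \]
  This is a Schur function, being the feedback connection of the
  contractions $b$ and $U$.  As $\psi$ was arbitrary,
  Proposition~\ref{prop:transfer} applies to $f$.
\end{proof}

\section{Long matrix products}

Fix $d$.  For $n\ge1$ and even $R\ge4$, take matrix variables
$v_{j,r}$, $1\le j\le d$, $1\le r\le R$.  The \emph{end blocks}
$v_{j,1}$ and $v_{j,R}$ have sizes $n\times1$ and $1\times n$.  The
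remaining \emph{middle blocks} are $n\times n$.  Let $X$ be the ball
formed by the blocks with $r$ odd, and $Y$ the ball formed by those
with $r$ even.  Define $\tau:X\times Y\to\D^d$ by
\[
  \tau_j=v_{j,R}\,v_{j,R-1}\cdots v_{j,1}.
\]

\begin{theorem}\label{thm:long}
  Let $p:\D^d\to M_q$ be holomorphic, and suppose $p\circ\tau$ splits
  for all $n$ and $R$.  Then
  $\|p(e^{-G_1},\dots,e^{-G_d})\|\le1$ for all commuting bounded
  operators $G_j$ with positive invertible real parts.
\end{theorem}

The factors of $\tau_j$ alternate between $X$ and $Y$.  The idea is
that, for large $n$, a Schur function on either ball alone can advance
the product by only a few factors.

\subsection{A Gaussian model}

Fix $R$ and an integer $K$.  Let $\xi_{j,r}$, $1\le r\le R-1$, be
random vectors in $\C^n$ with independent complex Gaussian entries of
mean zero and variance $1/n$.  Let $\mathcal F_l\subset L^2$ consist of
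the polynomials of degree at most $l$ in the entries and their
conjugates.  Let $N$ be the nilpotent shift
$\delta_l\mapsto\delta_{l+1}$ on the span of $\delta_0,\dots,\delta_K$.
Put
\[
  V_{j,1}=\xi_{j,1}N,\qquad
  V_{j,r}=\xi_{j,r}\xi_{j,r-1}^*\quad(1<r<R),\qquad
  V_{j,R}=\xi_{j,R-1}^*N .
\]
The entries of these matrices are commuting operators on the
$\C^{K+1}$-valued polynomials, and
\begin{equation}\label{eq:tauV}
  \tau_j(V)=N^2\prod_{r=1}^{R-1}\|\xi_{j,r}\|^2 .
\end{equation}
For $s\in\C^d$ write $sV=(s_jV_{j,r})$.

Let $c$ be an operator-valued polynomial of degree at most $k$,
bounded by one on $X$ or on $Y$, and let $s\in\overline\D{}^d$.  By
von Neumann's inequality for $N$ and the maximum principle,
$\|c(sV)\|\le\Lambda^k$ at each sample point, where
$\Lambda=\max(1,\max_{j,r}\|\xi_{j,r}\|^2)$.  Now
$\|\xi_{j,r}\|\to1$ in every $L^t$, $t<\infty$, as $n\to\infty$.  Also
$\|u\|_4\le3^{l/2}\|u\|_2$ for Hilbert space valued Gaussian
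polynomials $u$ of degree $l$, by hypercontractivity \cite{Ja}.  So by
H\"older's inequality, for fixed $k$ and $l$,
\begin{equation}\label{eq:contr}
  \|c(sV)u\|_2\le(1+o(1))\|u\|_2\qquad(\deg u\le l),
\end{equation}
uniformly in $c$, $s$ and $u$.  In the same way, $\tau_j(V)-N^2\to0$
in norm on polynomials of any fixed degree.

Let $\mathcal N_n=\bigoplus_{l=0}^K\mathcal F_l\otimes\delta_l$.

\begin{lemma}\label{lem:wick}
  Let $c$ be a homogeneous $B(\cE,\cE')$-valued polynomial of degree
  $k$, bounded by one on $X$ or on $Y$.  On $\cE\otimes\mathcal N_n$,
  the operator $c(V)$ is within $O(n^{-1/2})$ of an operator with
  range in $\cE'\otimes\mathcal N_n$.  If $k>K$, it is within
  $O(n^{-1/2})$ of zero.  The constants depend only on $d,R,K$ and
  $k$.
\end{lemma}

\begin{proof}
  Identify $L^2$ with symmetric Fock space \cite{Ja}, so that
  $\mathcal F_l$ is the space of at most $l$ particles.
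  Multiplication by a standard complex Gaussian $\zeta$ is creation of
  $\zeta$ plus annihilation of $\bar\zeta$.  No Gaussian occurs
  together with its conjugate among the blocks of one parity.  So all
  the creation and annihilation operators occurring in $c(V)$ commute.

  Polarize $c$ to a $k$-linear map, of norm at most $e^k$.  Expand it
  according to the block in each argument, and according to the choice
  of creation or annihilation for each Gaussian factor.  The number of
  terms does not depend on $n$.  A middle block contributes two
  indices and a factor $n^{-1}$.  An end block contributes one index
  and a factor $n^{-1/2}N$.

  In a given term, arrange the coefficients in a block matrix $M$, with
  rows labelled by the creation indices and columns by the
  annihilation indices.  Move the annihilators to the right.  Apart
  from the powers of $n$ and $N$, the term acts on each particle space
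  as a constant, independent of $n$, times $M\otimes1$ followed by
  symmetrization.

  We estimate $\|M\|$ one argument at a time.  Let $\mu$ be an
  operator-valued linear map on a block, with values $\mu_\alpha$ at
  the matrix units.  Any block matrix made from the $\mu_\alpha$ has
  norm at most $(\sum\|\mu_\alpha\|^2)^{1/2}$.  This is at most
  $n\|\mu\|$ for a middle block and $n^{1/2}\|\mu\|$ for an end block,
  which the normalizing factors cancel.  For a middle block with two
  creations the matrix is a column, and there is a better bound.
  Integrating over the unitary group,
  \[
    \sum_\alpha\mu_\alpha^*\mu_\alpha
    =n\int\mu(U)^*\mu(U)\,dU\le n\|\mu\|^2 .
  \]
  So every term containing such a block is $O(n^{-1/2})$.

  In each remaining term, every middle block contains an annihilator.
  Suppose such a term has $k_0$ end blocks and is nonzero on
  $\cE\otimes\mathcal F_l\otimes\delta_l$.  Then $k-k_0\le l$, and the
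  factor $N^{k_0}$ forces $l+k_0\le K$.  Hence $k\le K$.  The term
  adds at most $k_0$ particles, so it maps into
  $\cE'\otimes\mathcal F_{l+k_0}\otimes\delta_{l+k_0}$.
\end{proof}

\subsection{Polynomials of bounded degree near the identity}

\begin{lemma}\label{lem:trotter}
  Let the $G_j$ be as in Theorem~\ref{thm:long}.  There is a constant
  $C$, depending only on $K$ and the $G_j$, such that every
  operator-valued Schur polynomial $Q$ on $\D^d$ of degree at most $K$
  satisfies
  \[
    \|Q(e^{-G_1/R},\dots,e^{-G_d/R})\|\le1+CR^{-2}\qquad(R\ge1).
  \]
\end{lemma}

\begin{proof}
  The coefficients of $Q$ are contractions.  Expanding each monomial
  to first order in $1/R$ shows that the operator in question is
  within $CR^{-2}$ of
  \[
    \frac1d\sum_{j=1}^dQ(1,\dots,1,e^{-dG_j/R},1,\dots,1).
  \]
  Each summand is a contraction, by von Neumann's inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:long}}

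Fix $R$ and $K$.  For each $n$ write $p\circ\tau=W(b,a)$.  For a
multi-index $\alpha$, let $a_\alpha$ and $b_\alpha$ be the parts of
$a$ and $b$ which, for each $j$, are homogeneous of degree $\alpha_j$
in the blocks $v_{j,\cdot}$.  They are bounded by one.

Pass to ultraproducts over $n$ of the coefficient spaces tensored with
$\mathcal N_n$.  By \eqref{eq:contr} and Lemma~\ref{lem:wick},
$a_\alpha(V)$ and $b_\alpha(V)$ induce operators $A_\alpha$ and
$B_\alpha$ between these spaces, which vanish for $|\alpha|>K$.  Put
\[
  A(s)=\sum A_\alpha s^\alpha,\qquad B(s)=\sum B_\alpha s^\alpha .
\]
Apply \eqref{eq:contr} to the Fej\'er means
$\sum_{|\alpha|<k}(1-|\alpha|/k)a_\alpha$, let $n\to\infty$, and then
let $k\to\infty$.  This shows that $A$ is a Schur polynomial on
$\D^d$, and the same holds for $B$.  Also $A(0)=0$.  The essential
point is that their degrees are at most $K$, however large $R$ is.

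The coefficient of each $s^\alpha$ in the identity
\[
  p(s_1^R\tau_1,\dots,s_d^R\tau_d)=W(b(sy),a(sx))
\]
is a polynomial identity involving finitely many products of
homogeneous parts of $a$ and $b$.  Substitute $V$.  By
\eqref{eq:contr}, the errors in Lemma~\ref{lem:wick} remain negligible
in any fixed product.  Using \eqref{eq:tauV}, we obtain the identity
of formal power series
\begin{equation}\label{eq:formal}
  p(s_1^RN^2,\dots,s_d^RN^2)=W(B(s),A(s)).
\end{equation}
The space on which $N$ acts here contains the constants
$1\otimes\C^{K+1}$ as an invariant subspace.

Let $S_j=e^{-G_j/R}$ and $\beta=1+CR^{-2}$.  By
Lemma~\ref{lem:trotter} and the Schwarz lemma,
$\|B(\lambda S)\|\le\beta$ and $\|A(\lambda S)\|\le|\lambda|\beta$ for
$\lambda\in\D$.  So \eqref{eq:formal} may be evaluated at
$s=\lambda S$ when $|\lambda|<\beta^{-2}$.  Take $\lambda=\beta^{-3}$.
Since $W(B,A)=\beta\,W(B/\beta,\beta A)$,
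\[
  \|p(\beta^{-3R}e^{-G}\otimes N^2)\|\le\beta ,
\]
where $e^{-G}=(e^{-G_1},\dots,e^{-G_d})$.  As $R\to\infty$,
$\beta^R\to1$.  Hence $\|p(e^{-G}\otimes N^2)\|\le1$.

Compress the second factor to the unit vector
$(K+1)^{-1/2}\sum\delta_l$.  This multiplies the homogeneous part of
$p(e^{-G})$ of degree $k$ by $\max(0,1-2k/(K+1))$.  The $e^{-G_j}$ are
strict contractions, so letting $K\to\infty$ gives
$\|p(e^{-G})\|\le1$. \qed

\section{Proof of the universality theorem, Theorem~\ref{thm:main}}

\subsection{One function at a time}

\begin{proposition}\label{prop:one}
  Let $f:\D^d\to M_q$ be holomorphic.  If
  $\|f\circ\varphi\|_\SA\le1$ for every Agler map
  $\varphi:\D^3\to\D^d$, then $\|f\|_\SA\le1$.
\end{proposition}

\begin{proof}
  Let $c(z)=(1-z)/(1+z)$.  For $\epsilon>0$, the map
  $g_\epsilon(z)=c(c(z)/\epsilon)$ is an automorphism of $\D$.  Put
  $p(s)=f(g_\epsilon(s_1),\dots,g_\epsilon(s_d))$.  Then $p$ satisfies
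  the same hypothesis as $f$.

  Let $X,Y,\tau$ be as in Section~5, and let $\phi,\omega,\psi$ be as
  in Theorem~\ref{thm:split}.  By And\^o's theorem, each block of
  $\phi(z_1,z_2)$ and of $\psi(\omega(z_1,z_2),z_3)$ is contractive on
  commuting triples of strict contractions.  So is any product of
  blocks.  Hence $\tau(\phi,\psi(\omega,z_3))$ is an Agler map, and by
  Theorem~\ref{thm:split}, $p\circ\tau$ splits.

  Given commuting strict contractions $T_j$, apply
  Theorem~\ref{thm:long} with $G_j=2\epsilon c(T_j)$.  As
  $\epsilon\to0$,
  \[
    g_\epsilon(e^{-G_j})
    =c\bigl(\epsilon^{-1}\tanh(\epsilon c(T_j))\bigr)\to T_j
  \]
  in norm.  Therefore $\|f(T)\|\le1$.
\end{proof}

\subsection{Gluing countably many functions}

\begin{lemma}\label{lem:glue}
  There are automorphisms $m_k$ of $\D$ with the following property.
  For any sequence $f_k$ in the unit ball of $\SA_3$ there is a
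  $\D$-valued $f$ in that ball such that
  $\|f\|_\infty\le\sup_k\|f_k\|_\infty$ and
  \[
    f(m_k(z_1),z_2,z_3)-f_k(z)\to0\quad\text{locally uniformly.}
  \]
\end{lemma}

\begin{proof}
  Partition the circle into arcs $E_l$ of measure $2^{-l}$, $l\ge1$.
  Let $\theta_k$ be outer, with $|\theta_k|^2=1-2^{-k}$ on $E_k$ and
  $|\theta_k|^2=2^{-k-l}$ on $E_l$ for $l\ne k$.  Then
  $\sum|\theta_k|^2<1$ in $\D$.  Choose $m_k(0)$ near the midpoint of
  $E_k$, and multiply $\theta_k$ by a unimodular constant, so that
  $\theta_k(m_k(0))\to1$.  Then $\theta_k\circ m_k\to1$ locally
  uniformly.  Put
  \[
    f(z)=\sum_k\theta_k(z_1)\,f_k(m_k^{-1}(z_1),z_2,z_3)\,\theta_k(z_1).
  \]
  This is the product of a row, a diagonal matrix and a column, each
  contractive on commuting strict contractions.  The other assertions
  follow from $\sum|\theta_k|^2<1$.
\end{proof}

\subsection{Conclusion}

Fix $d$ and $q$.  The holomorphic functions $\D^d\to M_q$ form a
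separable metrizable space.  By Proposition~\ref{prop:one}, the set
$\{f:\|f\|_\SA>1\}$ is covered by the open sets
$\{f:\|f\circ\varphi\|_\SA>1\}$, where $\varphi$ runs over the Agler
maps.  Countably many of them suffice.

List these maps, for all $d$ and $q$, as $\varphi^{(k)}$, with each
occurring infinitely often.  Pad each with zero coordinates to make it
an infinite sequence.  Let $\varphi_j$ be obtained from
$(\varphi^{(k)}_j)_k$ by Lemma~\ref{lem:glue}.

Suppose $\|f\|_\SA>1$, and choose a listed map $\varphi$ with
$\|f\circ\varphi\|_\SA>1$.  Then $f\circ\varphi$ is a locally uniform
limit of functions obtained from $f(\varphi_1,\dots,\varphi_d)$ by
automorphisms in the first variable.  So
$\|f(\varphi_1,\dots,\varphi_d)\|_\SA>1$.  Thus (ii) implies (i).  The
converse holds for every Agler map. \qed

\section{Hidden spectrum}

We now prove Theorem~\ref{thm:spec}.  Let $u$ be the homogeneous
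quadratic of Kaijser and Varopoulos \cite{Va}, normalized so that
$\|u\|_\infty<\|u\|_\SA=1$.  The function $H=(1-u)/(1+u)$ has real
part at least some $b>0$ on $\D^3$.  It is accretive on commuting
strict contractions.  Choose $t$ with $e^{-tb}\le\epsilon$, and on
$(\D^3)^J$ define
\[
  F_J=\exp\Bigl(-\frac tJ\sum_{l=1}^JH(z^{(l)})\Bigr).
\]
Then $\|F_J\|_\SA\le1$ and $\|F_J\|_\infty\le\epsilon$.

Let $\eta>0$.  Choose a strict triple $T$ and a unit vector $\zeta$
with $\|u(T)\zeta\|^2>1-\eta$.  Replacing $T$ by $iT$ if necessary,
we have $\|(1+u(T))\zeta\|\ge1$.  Let $\xi$ be the normalization of
$(1+u(T))\zeta$, and put $h=\langle H(T)\xi,\xi\rangle$.  Then
\[
  \re h\le1-\|u(T)\zeta\|^2<\eta .
\]
Let $T^{(l)}$ be $T$ acting in the $l$th factor of a $J$-fold tensor
product.  The vectors $(H(T^{(l)})-h)\xi^{\otimes J}$ are orthogonal.
So $\xi^{\otimes J}$ is an eigenvector of $J^{-1}\sum_lH(T^{(l)})$
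with eigenvalue $h$, up to an error $O(J^{-1/2})$.  It follows that
$\liminf_J\|F_J^k\|_\SA\ge e^{-kt\eta}$.  Since $\eta$ is arbitrary,
$\sup_J\|F_J^k\|_\SA=1$ for every $k$.

Apply Lemma~\ref{lem:glue} to a list in which each
$F_J(\varphi_1,\dots,\varphi_{3J})$ occurs infinitely often.  The
resulting $f$ has $\|f\|_\infty\le\epsilon$.  By
Theorem~\ref{thm:main} and lower semicontinuity, $\|f^k\|_\SA=1$ for
all $k$.  Thus $f$ has spectral radius one in $\SA_3$.  After
multiplication by a unimodular constant, $1$ is in its spectrum. \qed

\section{Examples}

\subsection{Commutative operator algebras}

Let $\mathcal B$ be a separable, norm closed, unital commutative
algebra of Hilbert space operators.  Choose a sequence $T_j$ dense in
its unit ball.  By Theorem~\ref{thm:main}, the map
$p(\varphi_1,\varphi_2,\dots)\mapsto p(T_1,T_2,\dots)$ is well defined
and contractive on polynomials.  Its extension to the closed algebra
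generated by $1$ and the $\varphi_j$ maps the unit ball onto a dense
subset of the unit ball of $\mathcal B$.  So $\mathcal B$ is
isometrically a quotient of this one subalgebra of $\SA_3$.

In particular this applies to the algebras $P(F)$ of \cite{DMM}, with
their interpolation norms, for every commutative semigroupoid and
every collection of test functions.

\subsection{Von Neumann's inequality and $Q$-algebras}

Varopoulos \cite{Va} found homogeneous cubics $p$, in increasingly many
variables, for which $\|p\|_\SA/\|p\|_\infty$ is unbounded.  Composing
with the $\varphi_j$ shows that von Neumann's inequality for three
commuting contractions fails with every constant, as announced in
\cite{VN}.  More is true.  By Davie's criterion \cite{Da}, in a Banach
algebra isomorphic to a quotient of a uniform algebra, such cubics
satisfy $\|p(x_1,x_2,\dots)\|\le C\|p\|_\infty$ on the unit ball.
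Hence $\SA_3$ is not isomorphic to a quotient of any uniform algebra.

\subsection{A universal triple}

Take a countable direct sum $Z$ of commuting triples of strict
contractions which attains the Agler norm of every matrix polynomial
in the $\varphi_j$.  Define $\varphi_j(Z)$ summand by summand.  Let
$T_1,T_2,\dots$ be any commuting contractions on a Hilbert space
$\mathcal H$.  By Theorem~\ref{thm:main} and Arveson's dilation
theorem \cite{Ar}, there is a $*$-representation $\pi$ of the unital
$C^*$-algebra generated by the $\varphi_j(Z)$, on a space containing
$\mathcal H$, such that
\[
  p(T_1,T_2,\dots)
  =P_{\mathcal H}\,\pi\bigl(p(\varphi_1(Z),\varphi_2(Z),\dots)\bigr)
  \big|_{\mathcal H}
\]
for all polynomials $p$.

\end{document}
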